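# The Nekhoroshev exponent of steep Hamiltonians: only every third steepness index counts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nekhoroshev's theorem confines the actions of an analytic perturbation of a steep Hamiltonian for times $\exp(c\varepsilon^{-a})$. The best known exponent is $a=1/(2n\alpha_1\cdots\alpha_{n-2})$, where the $\alpha_j$ are the steepness indices. It is due to Guzzo, Chierchia and Benettin, who conjectured that it is optimal. We disprove this conjecture and find the true order. For every $n\ge4$, the best exponent valid for all Hamiltonians with indices at most $\alpha$ has order $\alpha^{-\lfloor n/3\rfloor}$ as $\alpha\to\infty$, instead of $\alpha^{-(n-2)}$. This follows from a new stability theorem and matching analytic examples of Arnold diffusion. We also show that exponential decay of the exponent in $n$ is exceptional: an open dense set of integrable Hamiltonians has $a\ge n^{-C\log n}$.

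## 1. Introduction

Let $n\ge3$, let $B\subset\mathbb R^n$ be the closed unit ball, and let $h$ be real analytic near $B$. Write $\omega=\nabla h$. For a linear subspace $V$ put $d_V(p)=|\pi_V\omega(p)|$, where $\pi_V$ is the orthogonal projection.

The function $h$ is *steep with indices* $\alpha_1,\dots,\alpha_{n-1}\ge1$ if $\omega\ne0$ on $B$ and there are $c,\xi_0>0$ such that
$$\max_{0\le\xi'\le\xi}\ \min_{u\in V,\ |u|=\xi'}d_V(p+u)\ge c\,\xi^{\alpha_j}$$
for all $p\in B$, all $\xi\le\xi_0$ and all $j$-dimensional $V\perp\omega(p)$.

Let $\|f\|_\sigma$ be the supremum of a real analytic function $f$ on the complex $\sigma$-neighbourhood of $B\times\mathbb T^n$. Call $a>0$ a *stability exponent* of $h$ if for every $\sigma>0$ there are $b,c,C>0$ with the following property. For all small $\varepsilon$ and all $f$ with $\|f\|_\sigma\le1$, every orbit of $h+\varepsilon f$ with initial action $p(0)\in\frac12B$ satisfies
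$$|p(t)-p(0)|\le C\varepsilon^b\qquad\text{for }|t|\le\exp(c\varepsilon^{-a}).$$
Let $a(h)$ be the supremum of the stability exponents. Let $a_n(\alpha)$ be the infimum of $a(h)$ over all steep $h$ whose indices are at most $\alpha$.

### Known results

Nekhoroshev [N] proved that $a(h)>0$ for steep $h$.

The quasi-convex case is settled. Lochak–Neishtadt [LN] and Pöschel [P] obtained $1/(2n)$, Bounemoura–Marco [BM] improved this, and Zhang–Zhang [ZZ] proved $a(h)\ge1/(2(n-2))$. The last value matches the examples of Bessi [Be] and Zhang [Z].

In the general steep case the best result is that of Guzzo, Chierchia and Benettin [GCB]:
$$a(h)\ge\frac1{2n\,\alpha_1\alpha_2\cdots\alpha_{n-2}}.\tag{1}$$
They conjectured that (1) is optimal, and it is still quoted as a conjecture in [CDG]. The same product governs the Hölder case [BMM].

Nekhoroshev conjectured that convex systems are the most stable steep systems; see [GLF] for numerical evidence. I know of no earlier proof that the optimal time exponent depends on the indices.

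Steepness is generic (see [Ba]), but the known exponents for generic non-convex $h$ are at least exponentially small in $n$. Indeed, if the Hessian is indefinite on $\omega^\perp$ at some point, then $\alpha_j\ge2$ for all $j\le n-2$. For the prevalent Hamiltonians of [Ni2, BN], the exponent stated in [BN] is $\frac13(2n)^{-3n}$.

### New results

Put $r=\lfloor n/3\rfloor$, set $\alpha_j=1$ for $j\le0$, and define
$$A_j=\max(\alpha_j+\alpha_{j-1}-1,\ \alpha_{j-2}),\qquad \mathcal A=A_{n-2}A_{n-5}A_{n-8}\cdots.$$
The product runs over positive subscripts and has $r$ factors.

**Theorem A.** Every steep $h$ has the stability exponent $a=1/(3n^3\mathcal A)$, with $b=a/\alpha_{n-1}$.

**Theorem B.** Let $n\ge4$ and let $\beta\ge3$ be an integer. There is a polynomial $h$, steep with all indices at most $2\beta+n^2$, with the following property. For every $\sigma>0$ and all small $\varepsilon$, there are $f$ with $\|f\|_\sigma\le1$ and an orbit of $h+\varepsilon f$ with $p(0)\in\frac12B$ such that
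$$|p(t)-p(0)|\ge\tfrac16\qquad\text{for some }0<t\le\exp\big(C\varepsilon^{-1/\beta^r}\log^2\varepsilon\big).$$

**Corollary.** For $n\ge4$ and $\alpha\ge n^2+6$,
$$\frac1{3n^3}\,(2\alpha-1)^{-\lfloor n/3\rfloor}\ \le\ a_n(\alpha)\ \le\ \Big\lfloor\frac{\alpha-n^2}2\Big\rfloor^{-\lfloor n/3\rfloor}.$$

So (1) fails to be optimal in every dimension $n\ge4$. The indices do multiply, but only one in three contributes. The examples of Theorem B are very degenerate, and typical Hamiltonians behave much better.

**Theorem C.** Let $D=16n^2$. There is a set $\mathcal G$ of analytic functions, open in the $C^D(B)$ topology, such that:

1. for every analytic $h$, we have $h+P\in\mathcal G$ for all polynomials $P$ of degree at most $D$ outside a closed set of measure zero;
2. every $h\in\mathcal G$ satisfies $a(h)\ge(100n^3)^{-5-2\log_2n}$.

The constants are not optimized. In particular, (1) remains better than Theorem A when the indices are close to $1$, and Theorem C is an improvement only for large $n$. I do not claim sharpness for $n=3$, for arbitrary unequal indices, or in Theorem C.

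### Method

As in Bambusi–Langella [BL], we separate the geometry from the analysis and regard an orbit as a path that can move only along the resonances present at its position. The new ingredient in Theorem A is conservation of energy, used without convexity through a quantitative Sard argument in the spirit of Yomdin [Y]. Tame geometry was used earlier in this subject in [Ni1, Ni2, Ba].

In Theorem B, each block of three actions sweeps a frequency of the next block across resonances. The first sweep comes from a pendulum, as in the modulational diffusion of [CLSV]. Orbits are built with a version of Arnold's mechanism [A] and a separatrix map (compare [T]), for which we prove the estimates we need.

For Theorem C we show that a drifting orbit forces a function close to $h$ to satisfy an overdetermined system of equations.

Throughout, $c$ and $C$ denote positive constants independent of the small and large parameters.

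## 2. Tools

Let $K$ be a large integer. A *$K$-subspace* is a subspace spanned by integer vectors with $|k|_1\le K$. There are at most $(3K)^{nj}$ of dimension $j$, and at most $(3K)^{n^2}$ in all. Define
$$R_\eta(p)=\operatorname{span}\{k\in\mathbb Z^n:\ |k|_1\le K,\ |k\cdot\omega(p)|\le\eta\}.$$
Independent integer vectors span a parallelepiped of volume at least $1$, so Cramer's rule gives
$$d_{R_\eta(p)}(p)\le nK^{n-1}\eta.\tag{2}$$
Directly from the definition,
$$R_\eta(p')\subset R_\eta(p)\ \text{ for $p'$ near }p,\qquad R_{\eta/2}(p')\subset R_\eta(p)\ \text{ for }|p'-p|\le c\eta/K.\tag{3}$$

An *arc* is the action component of an orbit of $h+\varepsilon f$ over a compact time interval of length at most $e^{c_0K}$, contained in $\frac34B$. Here $c_0=c_0(\sigma)$ is small. Along an arc $|h-E|\le\varepsilon$, where $E$ is the energy of the orbit.

**Lemma 1.** Let $\eta\le K^{-3}$ and $\varepsilon\le\eta^3$. Suppose that $R_\eta\subset V$ along an arc $\Gamma$, where $V$ is a $K$-subspace. Then $\Gamma$ lies within $CK\varepsilon/\eta$ of $p+V$, for every $p\in\Gamma$.

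*Proof.* We use Pöschel's Normal Form Lemma [P, p. 192], which requires no convexity. Suppose that $|k\cdot\omega|\ge\eta$ on $\Gamma$ for all integer $k\notin V$ with $|k|_1\le K$, and that $\varepsilon\le c\eta^2/K^2$. The lemma gives a symplectic change of variables over the $c\eta/K$-neighbourhood of $\Gamma$ that moves the actions by at most $CK\varepsilon/\eta$. In the new variables the Hamiltonian has only harmonics in $V$, up to an analytic remainder of size $C\varepsilon e^{-cK}$ on a fixed strip in the angles.

These hypotheses hold here. The displacement is much smaller than $\eta/K$, so the new coordinates cover $\Gamma\times\mathbb T^n$. In time $e^{c_0K}$ the new actions move transversally to $V$ by at most $C\varepsilon$. ∎

"Definable" means definable in the o-minimal structure $\mathbb R_{\rm an}$, which contains $h|_B$ and all semialgebraic sets. We use dimension theory, definable choice, and the following consequence of choice and cell decomposition [DM].

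**(T)** For a definable family of bounded sets $A\subset\mathbb R^n$ and functions $\lambda:A\to\mathbb R$, there is a constant $C$ with these properties. Each $A$ has at most $C$ connected components. Apart from at most $C$ points, $\lambda(A)$ is a union of at most $C$ open intervals. Over each interval, $\lambda$ has a $C^1$ section with monotone coordinates, and hence of length at most $n\operatorname{diam}A$.

Subspaces and thresholds always enter as real parameters of the family, so $C$ does not depend on them.

**Lemma 2.** Let $h$ be steep and let $\Pi$ be an affine plane with direction $V$, where $\dim V=j\le n-1$. The points of $\frac34B$ within $\zeta$ of $\Pi$ at which $d_V\le\zeta$ are covered by $C$ sets of diameter at most $C\zeta^{1/\alpha_j}$.

*Proof.* We may assume that $j\ge1$ and that $\zeta$ is small. The projections of these points to $\Pi$ lie in $\{p\in\Pi\cap\frac78B:d_V(p)\le C\zeta\}$, which has at most $C$ components. Let $Z$ be one of them and let $p\in Z$.

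Since $|\omega|\ge c$, there is a rotation $O$ with $|O-\mathrm{Id}|\le C\zeta$ and $OV\perp\omega(p)$. On the connected set $p+O(Z-p)$ we have $d_{OV}\le C\zeta$. This set meets every sphere about $p$ of radius at most $\frac12\operatorname{diam}Z$, so steepness gives the bound. ∎

## 3. Proof of Theorem A

The next lemma removes three resonances at the cost of a single power.

**Lemma 3.** Let $h$ be steep, $0\le j\le n-2$ and $\delta\le K^{-n}$. Put $\eta=(K^{-2n^2}\delta)^{A_j}$ and assume $\varepsilon\le\eta^3$. If an arc of diameter at least $\delta$ contains a point $p_0$ with $\dim R_\delta(p_0)\le j$, then it contains a point with $\dim R_\eta\le j-3$. In particular, no such arc exists when $j\le2$.

*Proof.* Put $V=R_\delta(p_0)$ and $\Pi=p_0+V$. By (3) there is a subarc $\Gamma\ni p_0$ of diameter $c\delta/K$ on which $R_\eta\subset V$. Suppose, for a contradiction, that $\dim R_\eta\ge j-2$ on $\Gamma$.

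Set $\rho=K^{2n-n^2}\delta$ and $\mu=K^n\eta$. Then
$$\mu\le\mu\delta/\rho\le K^{-3n}\rho^{A_j}.\tag{4}$$
By Lemma 1, $\Gamma$ is within $CK\eta^2\le\delta\mu/K$ of $\Pi$. By (2), $d_{R_\eta(p)}(p)\le\mu$ at every point.

*Step 1. The set $Z=\{p\in\Gamma:\dim R_\eta(p)\ge j-1\}$ is covered by $CK^{n^2-3n}$ sets of diameter at most $C\rho$.*

If $Z$ is nonempty, then $\dim V\in\{j-1,j\}$. By Lemma 2, the points of $\Gamma$ with $d_V\le\rho^{\alpha_{\dim V}}$ are covered by $C$ such sets. By (4), they include all points with $R_\eta=V$.

If any point $p\in Z$ remains, then $\dim V=j$, the space $U=R_\eta(p)$ is a hyperplane of $V$, and $d_V(p)>\rho^{\alpha_j}$. There are at most $CK^{n^2-3n}$ possibilities for $U$. Fix one, and let $\nu\in V$ be a unit normal to it. The projections to $\Pi$ of the corresponding points lie in
$$A=\{p\in\Pi:\ |p-p_0|\le\delta,\ \ |h(p)-E|\le\delta\mu,\ \ d_U(p)\le2\mu,\ \ |\nu\cdot\omega(p)|\ge\tfrac12\rho^{\alpha_j}\}.$$

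Apply (T) to $\lambda(p)=\nu\cdot p$ on $A$. For a section $\gamma$ over an interval $J$,
$$(h\circ\gamma)'=\nu\cdot\omega(\gamma)+\pi_U\omega(\gamma)\cdot\gamma'.$$
The first term on the right has constant sign. Integration gives $\frac12\rho^{\alpha_j}|J|\le2\delta\mu+4n\delta\mu$. By (4), $|J|\le CK^{-3n}\rho^{\alpha_{j-1}}$.

The points under consideration therefore lie within $\rho^{\alpha_{j-1}}$ of one of $C$ affine planes with direction $U$. They also satisfy $d_U\le\rho^{\alpha_{j-1}}$. Lemma 2 completes Step 1.

*Step 2.* Outside $Z$ we have $\dim R_\eta=j-2$. By (3), the set of times spent outside $Z$ is relatively open, and $R_\eta$ equals a constant space $W$ on each of its components. There $d_W\le\mu\le\rho^{\alpha_{j-2}}$. By Lemmas 1 and 2, each such excursion has diameter at most $C\rho$.

Hence the connected set $\Gamma$ is itself covered by $CK^{n^2-3n}$ sets of diameter at most $C\rho$. This gives $c\delta/K\le CK^{-n}\delta$, which is false for large $K$. ∎

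*Proof of Theorem A.* Let $K=\lfloor\varepsilon^{-a}\rfloor$ and $\delta=K^{-n}$, and consider an arc. By (2) and $|\omega|\ge c$, we have $\dim R_\delta\le n-1$ everywhere.

If equality holds along the whole arc, then $R_\delta$ is constant by (3). Lemmas 1 and 2 then bound the diameter by $CK^{-1/\alpha_{n-1}}$.

Otherwise the diameter is less than $\delta$. If it were not, we could apply Lemma 3 successively with $j=n-2,n-5,\dots$, using each $\eta$ as the next $\delta$, and reach a contradiction once $j\le2$. It remains to check the condition $\varepsilon\le\eta^3$. Each step replaces $K^{-s}$ by $K^{-A_j(s+2n^2)}$, and there are at most $(n+1)/3$ steps. So every $s$ that occurs satisfies
$$s\le\big(n+\tfrac23n^2(n+1)\big)\mathcal A\le n^3\mathcal A,$$
and the condition holds.

Thus every arc has diameter at most $C\varepsilon^{a/\alpha_{n-1}}$. In particular, an orbit starting in $\frac12B$ cannot leave $\frac34B$ within time $e^{c_0K}$. ∎

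## 4. The example and its resonant path

Let $n\ge4$. Write the actions as $x,y,z\in\mathbb R^r$ and $w\in\mathbb R^{n-3r}$. Define
$$h=z_r+\frac12\Big(|w|^2+|y|^2+\sum_{s<r}z_s^2\Big)-x\cdot y-\frac12\sum_{s=1}^rx_s^{2\beta}P_s(x_s).\tag{5}$$
The $P_s$ are polynomials of degree less than $n^2$. Their coefficient vector $\mathbf c$ ranges over a small cube centred at $P_s\equiv1$, so that $\frac12\le P_s\le2$ on $[-2,2]$.

### Steepness

**Lemma 4.** For almost every $\mathbf c$, the function (5) is steep with all indices equal to $\alpha=2\beta+n^2$.

*Proof.* Fix $s\le r$, a dimension $1\le j\le n-1$, and $\varrho=2^{-i}$. Let $\mathcal B$ be the set of $\mathbf c$ for which there are an affine $j$-plane $\Pi$ with direction $V$, a number $E$, and points $p_1,\dots,p_{n^2}\in\Pi\cap2B$ such that:

- $|h(p_l)-E|\le\varrho^\alpha$ and $d_V(p_l)\le\varrho^\alpha$ for every $l$;
- the numbers $x_s(p_l)$ are at distance at least $\varrho$ from each other and from $0$.

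We claim that the measure $m$ of $\mathcal B$ is at most $C\varrho$.

Choose $\Pi$, $E$ and the $p_l$ as semialgebraic functions of $\mathbf c\in\mathcal B$, with complexity independent of $\varrho$. A real semialgebraic function $\psi$ of bounded complexity is $C^1$ off a null set and has boundedly many intervals of monotonicity on each line. Hence $\int|\nabla\psi|\le C\sup|\psi|$. If $m>0$, there is therefore an interior point of $\mathcal B$ at which all the choices are differentiable and
$$|\partial_{\mathbf c}p_l|\le C/m,\qquad|\partial_{\mathbf c}[h_{\mathbf c}(p_l)-E]|\le C\varrho^\alpha/m.$$

The pair $(\Pi,E)$ ranges over a manifold of dimension $(j+1)(n-j)+1<n^2$. So there is a unit variation $\dot P$ of $P_s$ alone along which $\Pi$ and $E$ have zero derivative. Then $\dot p_l\in V$, which gives $|\omega(p_l)\cdot\dot p_l|\le C\varrho^\alpha/m$. Consequently
$$|x_s^{2\beta}\dot P(x_s)|\le C\varrho^\alpha/m\quad\text{at every }p_l.$$
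By Lagrange interpolation, the left side is at least $c\varrho^{2\beta+n^2-1}$ for some $l$. This proves the claim.

By Borel–Cantelli, almost every $\mathbf c$ lies in only finitely many of the sets $\mathcal B$. Fix such a $\mathbf c$. We have $\omega\neq0$ because $\partial_{z_r}h=1$.

Suppose that, in a plane $\Pi=p+V$ with $p\in B$, the set $\{d_V\le\delta\}$ meets every sphere about $p$ of radius at most $\xi$. Here $\delta=c'\xi^\alpha$, with $c'$ and $\xi$ small. By (T), some component $Z$ of $\{d_V\le\delta\}\cap\Pi\cap2B$ has diameter at least $c\xi$. By (T) with $\lambda=h$, the oscillation of $h$ on $Z$ is at most $C\delta$.

Take two points of $Z$ with difference $\Delta$, where $|\Delta|\ge c\xi$. Since $\Delta\in V$, we have $\Delta\cdot\omega=O(\delta)$ at both points. Subtracting these two relations gives
$$|\Delta w|^2+|\Delta y|^2+\sum_{s<r}|\Delta z_s|^2\le C(|\Delta x|^2+\delta).$$
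Either relation then gives $|\Delta z_r|\le C(|\Delta x|+\sqrt\delta)$. Hence some $x_s$ varies by at least $c\xi$ on $Z$. For small $c'$, this places $\mathbf c$ in a set $\mathcal B$ with $\varrho\asymp\xi$, which is impossible for small $\xi$. ∎

### The path

Fix such an $h$, and put $\phi_s(t)=t^\beta\sqrt{P_s(t)}$. Let $J\in\mathbb R^{n-3}$ collect the actions other than $x_1,y_1,z_1$. Then
$$h=G(J)+g_0(z_1)+\tfrac12y_1^2-x_1y_1-\tfrac12\phi_1(x_1)^2,$$
where $G$ is the restriction of $h$ to $x_1=y_1=z_1=0$. Let $q$ be a large integer. We use the following notation:

- if $r=1$: $g_0(z)=z$, $\ \nu(J)=1$ and $q_*=q$;
- if $r\ge2$: $g_0(z)=z^2/2$, $\ \nu(J)=\sqrt{-2G(J)}$ and $q_*=1$.

In both cases $\nu$ is the positive value of $g_0'(z_1)$ on the level $g_0+G=0$. Put
$$\ell=C_0\,q^{-\beta^{r-1}},\qquad\varepsilon=\ell^\beta.\tag{6}$$

**Lemma 5.** For a suitable $C_0$ and all large $q$, there are a set $\mathcal K\subset\mathbb Z^{n-3}\setminus\{0\}$ and a polygonal path in $\{|J|\le\frac13\}$ with the following properties. The set $\mathcal K$ has at most $Cq$ elements, each of length at most $Cq$. The path has at most $q^C$ edges, and its endpoints are at distance at least $\frac15$. Each edge is parallel to some $k\in\mathcal K$, called its label, and along the edge
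$$c\le\frac{\nu}{q_*\ell}\le1,\qquad|k\cdot\nabla G|\le\frac\nu5.\tag{7}$$

*Proof.* If $r=1$, then $G=|w|^2/2$. Take $C_0=1$ and move $w_1$ from $0$ to $\frac15$.

Let $r\ge2$ and keep $w=0$. With $Q=z_r+\frac12y_r^2-x_ry_r$, we have
$$G=Q-\tfrac12\phi_2(x_2)^2+\sum_{s=3}^r\Big[\tfrac12y_{s-1}^2-x_{s-1}y_{s-1}+\tfrac12z_{s-1}^2-\tfrac12\phi_s(x_s)^2\Big].$$

*The zigzag.* In the coordinates $(x_r,y_r,z_r)$, the quadric $Q=0$ has two families of rulings, with directions $(1,2,2x_r-y_r)$ and $(1,0,y_r)$. Start at $(1/q,0,0)$. Follow the first family until $x_r=2/q$, and then the second back to $x_r=1/q$. This increases $y_r$ by $2/q$. Repeat until $y_r\ge\frac15$.

Let $v_r$ be the direction of the current ruling, as written above. Then $qv_r$ is an integer vector. For $s<r$ let $v_s=e_{x_s}$. The variable $x_s$ will be changed only by moving along $v_s$, so that $Q$ stays zero.

*The blocks.* Define intervals
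$$X_r=[1/q,2/q],\qquad X_{s-1}=\big[\tfrac12\min_{X_s}\phi_s,\ 2\max_{X_s}\phi_s\big].$$
The elements of $X_s$ are comparable to $q^{-\beta^{r-s}}$. Block $2$ is the variable $x_2$, and block $s\ge3$ is $(y_{s-1},z_{s-1},x_s)$. A block is *in position* if $x_s\in X_s$ and, when $s\ge3$, also $y_{s-1}=0$ and $z_{s-1}=\phi_s(x_s)$.

Along our path every block will be within $C\varepsilon$ of being in position. Then $\nu^2=\phi_2(x_2)^2+O(\varepsilon)$. Since $\varepsilon=o(\ell^2)$, the first part of (7) holds for a suitable $C_0$. Moreover, up to errors $O(\varepsilon)$,
$$v_s\cdot\nabla G=-\phi_s\phi_s'\quad(s\ge2),\qquad\partial_{y_{s-1}}G=-x_{s-1},\quad\partial_{z_{s-1}}G=\phi_s\quad(s\ge3).\tag{8}$$
Note that $q\varepsilon=o(\ell)$ and $\phi_s'=O(q^{-2})$.

*Claim.* Suppose that blocks $2,\dots,s$ are in position. Then block $s$ can be moved to its position over any value in $X_s$, using $O(\varepsilon^{2-s})$ edges that satisfy (7). The higher blocks do not move, and the lower blocks end in position.

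For $s=2$, use one edge with label $qv_2$. It satisfies (7) by (8).

For $s\ge3$, use the three labels
$$q(e_{y_{s-1}}+e_{z_{s-1}}),\qquad q(e_{y_{s-1}}+2e_{z_{s-1}}),\qquad q(e_{y_{s-1}}+e_{z_{s-1}}+v_s).$$
By (8), the corresponding values of $k\cdot\nabla G$ are $q(\gamma\phi_s-x_{s-1})+O(q\varepsilon)$, with $\gamma=1,\ 2,\ 1-\phi_s'$ respectively.

Divide the desired motion of block $s$ into chords of length at most $\varepsilon$. Write each chord as a sum of three moves in these directions, each of length $O(\varepsilon)$. Before each move, use the claim for $s-1$ to set $x_{s-1}=\gamma\phi_s\in X_{s-1}$, evaluated at the start of the chord. During the move $k\cdot\nabla G=O(q\varepsilon)=o(\nu)$. This proves the claim.

Finally, apply the claim with $s=r$ to each of the $O(q)$ segments of the zigzag. ∎

## 5. Proof of Theorem B

We construct an orbit that follows the path of Lemma 5. In this section $x,y,z$ stand for $x_1,y_1,z_1$. Let $\varphi$ be the angle conjugate to $x$, and let $\theta$ be the angles conjugate to $I=(y,z,J)$.

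Put $\kappa=\exp(-q\log^2q)$. We write $A=\tilde O(A')$ if $|A|\le q^{Cq}|A'|$, and $A\approx A'$ if this holds in both directions. Fixed powers of $\varepsilon^{-1}$ and of $\log(1/\kappa)$ are $\tilde O(1)$, while $q^{Cq}\kappa^c\to0$.

### The perturbation

Choose distinct, equally spaced nodes $y^k\in[0,\varepsilon^2/2]$, indexed by $k\in\mathcal K$. Let $\chi_k$ be the Lagrange polynomials with $\chi_k(y^{k'})=\delta_{kk'}$. They have degree $O(q)$ and coefficients $\tilde O(1)$. Define
$$m_0=(64q_*,64,0),\qquad m_1=(9q_*,8,0),\qquad\hat k=(q_*,1,k),$$
$$F=\kappa^4\cos(m_0\cdot\theta)+\kappa^5\cos(m_1\cdot\theta)+\kappa^6\sum_{k\in\mathcal K}\chi_k(y)\cos(\hat k\cdot\theta),$$
$$U=1-\cos\varphi,\qquad u=U^6(2+\sin\varphi),\qquad f=\tfrac12x^2-\ell^2(U+uF).$$
For each $\sigma$, the norm $\|f\|_\sigma$ is bounded uniformly in $q$.

The first harmonic of $F$ splits the separatrix of the pendulum, and the second steers $y$. The value of $y$ selects the direction in which the remaining harmonics move $J$.

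### Using $\varphi$ as time

We work where $|y|\le2\varepsilon^2$ and $|I|\le1$. With $x=\ell X$ and $g=G+g_0+\frac12y^2$,
$$H=h+\varepsilon f=g(I)+\varepsilon\ell^2\big(W(X)-U-uF\big),$$
$$W=\tfrac12X^2-\frac y{\varepsilon\ell}X-\tfrac12\ell^{\beta-2}X^{2\beta}P_1(\ell X).$$
The function $W$ is a small analytic perturbation of $X^2/2$, with a critical point $X_*=O(\varepsilon/\ell)$. By the Morse lemma there is $\Xi(v)$, defined for $|v|\le2$ and analytic in $v$, $y/(\varepsilon\ell)$ and $\ell$, such that
$$W(\Xi(v))=W(X_*)+v^2.$$
As $q\to\infty$, $\Xi(v)$ tends to $\sqrt2\,v$ together with all its $v$-derivatives. Put
$$\mathcal E(I)=-\frac{g(I)}{\varepsilon\ell^2}-W(X_*),\qquad\varpi=-\varepsilon\ell^2\nabla\mathcal E=(y-\ell X_*,\ g_0'(z),\ \nabla G).$$

On the part of $\{H=0\}$ where $\dot\varphi>0$ we have $x=\ell\,\Xi(\sqrt{\mathcal E+U+uF})$, and the equations of motion become
$$\frac{dI}{d\varphi}=\partial_\theta x,\qquad\frac{d\theta}{d\varphi}=-\partial_Ix.$$
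From now on write $v=\sqrt{\mathcal E+U}$ and $\tau=\Xi'(v)/(2v)$. Make the symplectic substitution $\theta=\vartheta+\Theta(\varphi,I)$, where
$$\Theta=-\partial_I\int_\pi^\varphi\ell\,\Xi(v)\,d\varphi'=\frac1{\varepsilon\ell}\int_\pi^\varphi\big(\varpi-\ell(\Xi(v)-X_*)e_y\big)\,\tau\,d\varphi'.$$
The equations for $(I,\vartheta)$ have the same form, with $x$ replaced by
$$S=\ell\big(\Xi(\sqrt{v^2+uF})-\Xi(v)\big).$$

In the region $-U/3\le\mathcal E\le1$, the $j$-th $I$-derivatives of $\tau$ and $\Theta$ are $\tilde O(U^{-j-1/2})$. Since $u=O(U^6)$, we obtain, in the variables $(I,\vartheta)$,
$$\|S\|_{C^3}=\tilde O(\kappa^4U),\qquad\|S-\ell uF\tau\|_{C^2}=\tilde O(\kappa^8).$$

Multiply $S$ by a smooth function of $\mathcal E/U$ that equals $1$ above $-\frac14$ and $0$ below $-\frac13$. The first bound persists, so $d\mathcal E/d\varphi=\tilde O(\kappa^4U)$. Suppose that a solution has $\mathcal E\ge\kappa^9$ at both $\varphi=0$ and $\varphi=2\pi$. Integrating from the nearer endpoint gives $\mathcal E\ge\kappa^9-\tilde O(\kappa^4U)$ throughout. The cutoff is then inactive, so the solution is a true orbit of $H$. Its passage takes physical time $\tilde O(1)$, because $\dot\varphi\ge c\varepsilon\ell\sqrt{\kappa^9+U}$.

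On $\{0<\mathcal E<\frac12\}$, the map from $\varphi=0$ to $\varphi=2\pi$ therefore satisfies, in $C^1$,
$$I^+=I+\partial_\vartheta\mathcal L+\tilde O(\kappa^8),\qquad\vartheta^+=\vartheta+\tilde O(\kappa^4).\tag{9}$$
Here $\mathcal L$ is obtained from $F$ by replacing each $\cos(m\cdot\theta)$ with $\operatorname{Re}(M_me^{im\cdot\vartheta})$, where
$$M_m(I)=\ell\int_0^{2\pi}u\,\tau\,e^{im\cdot\Theta}\,d\varphi.$$
These coefficients are $\tilde O(1)$ in $C^1$.

The next passage starts with action $I^+$ and angle
$$\vartheta^{\rm new}=\vartheta^++T\varpi-T_1e_y,\qquad T=\frac1{\varepsilon\ell}\int_0^{2\pi}\tau\,d\varphi,\qquad T_1=\frac1\varepsilon\int_0^{2\pi}(\Xi(v)-X_*)\tau\,d\varphi,\tag{10}$$
all evaluated at $I^+$. We call $(I,\vartheta)\mapsto(I^+,\vartheta^{\rm new})$ the *return map*.

Regard $T$ and $T_1$ as functions of $(\mathcal E,y)$. We have $\partial_{\mathcal E}\tau\asymp-v^{-3}$, and $(\Xi(v)-X_*)\tau$ is analytic in $v$. Hence, for $\kappa^9\le\mathcal E\le\kappa^8$,
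$$-\partial_{\mathcal E}T\asymp\frac1{\varepsilon\ell\,\mathcal E},\qquad T,\ \partial_yT,\ \partial_{\mathcal E}T_1,\ \partial_yT_1=\tilde O(1).\tag{11}$$

### Size of the harmonics

Call $I$ *$k$-good* if $|y|\le\varepsilon^2$, $\kappa^9\le\mathcal E\le\kappa^8$, $g_0'(z)>0$, and $J$ is within $\kappa^{1/2}$ of an edge labelled $k$. At such a point $g_0+G=O(\varepsilon^3)$, and the first component of $\varpi$ is $O(\varepsilon)$. So (7) gives
$$m_0\cdot\varpi=(64+o(1))\nu,\qquad m_1\cdot\varpi=(8+o(1))\nu,\qquad\tfrac34\nu\le\hat k\cdot\varpi\le\tfrac54\nu.\tag{12}$$
We claim that at a $k$-good point
$$|M_m|\approx1\qquad\text{for }m=m_0,\ m_1,\ \hat k.\tag{13}$$

Let $m_y$ be the first component of $m$, and put $\Lambda=m_y/\varepsilon$, which tends to infinity. Then
$$\partial_\varphi(m\cdot\Theta)=\Lambda\,(\gamma-\Xi(v)+X_*)\,\tau,\qquad\gamma=\frac{m\cdot\varpi}{m_y\ell}\in[c,\tfrac32].$$
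The function $\Xi(v)-X_*$ is symmetric about $\varphi=\pi$ and tends to $2\sin(\varphi/2)$. So there are exactly two stationary points, $\varphi_1$ and $2\pi-\varphi_1$. They are uniformly nondegenerate and stay away from $0$, $\pi$ and $2\pi$.

By stationary phase, each contributes a term of modulus comparable to $\ell\Lambda^{-1/2}$. The ratio of the two moduli is $(2+\sin\varphi_1)/(2-\sin\varphi_1)$, which is bounded away from $1$. So the two terms cannot cancel.

Near the endpoints, $u/(\gamma-\Xi(v)+X_*)$ is uniformly Lipschitz. One integration by parts bounds that contribution by $O(\ell/\Lambda)$. Thus $|M_m|\asymp\ell\Lambda^{-1/2}$, which proves (13).

### One controlled step

An *admissible curve* is a $C^1$ curve $(I(s),\vartheta(s))$, $0\le s\le1/(\varepsilon\ell)$, in the section $\varphi=0$, such that
$$\kappa^9\le\mathcal E(I)\le\kappa^8,\qquad|I'|\le\kappa^7,\qquad|\vartheta'-\varpi(I)|\le\kappa.$$
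Its *base* is $I(0)$.

**Lemma 6.** Take an admissible curve with $k$-good base, and prescribe two signs. The return map sends a piece of this curve onto a curve that is admissible after reparametrization. The change $\Delta I$ of the base is $\tilde O(\kappa^4)$, and
$$|\Delta y|\approx\kappa^5,\qquad\Delta J=\sum_{k'\in\mathcal K}c_{k'}\chi_{k'}(y)\,k'+\tilde O(\kappa^7).$$
Here every $c_{k'}$ is $\tilde O(\kappa^6)$, and $|c_k|\approx\kappa^6$. The numbers $\Delta y$ and $c_k$ have the prescribed signs.

*Proof.* Evaluate $\varpi$, $\nu$ and $M_m$ at the base, and put
$$\psi_m(s)=m\cdot(\vartheta(0)+s\varpi)+\arg M_m.$$
For the three vectors in (13), these are the phases of $\mathcal L$ along the curve, up to $\tilde O(\kappa)$.

The parameter interval is much longer than $1/\nu$. Near its middle, choose $s$ so that $\sin\psi_{\hat k}$ has a prescribed value $\pm1$. By (12), a shift of at most $(1+o(1))\pi/(8\nu)$ gives $\sin\psi_{m_1}$ a prescribed value $\pm1$. A further shift of at most $\pi/(64\nu)$ reaches a zero $s_0$ of $\sin\psi_{m_0}$. At $s_0$, the first two phases are within $\pi/4$ of their prescribed values.

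By (9), (12) and (13),
$$\mathcal E(I^+(s))=\mu\sin\psi_{m_0}(s)+\tilde O(\kappa^5)\quad\text{in }C^1,\qquad\text{where }\mu\approx\kappa^4.$$
So, within $\tilde O(\kappa)$ of $s_0$, there is an interval on which $\mathcal E(I^+)$ runs monotonically through $[\kappa^9,\kappa^8]$, with derivative $\approx\kappa^4$.

By (11), $T$ varies by more than $1/(\varepsilon\ell)$ on this interval, and $ds/dT=\tilde O(\kappa^4)$. Use $T$, minus a constant, as the new parameter on a subinterval. Then (9)–(11) give
$$\frac{dI^+}{dT}=\tilde O(\kappa^8),\qquad\frac{d\vartheta^{\rm new}}{dT}=\varpi(I^+)+\tilde O(\kappa^4).$$
The image is therefore admissible.

By (9), the base changes by
$$\Delta I=d_0m_0+d_1m_1+\sum_{k'}c_{k'}\chi_{k'}(y)\,\hat k'+\tilde O(\kappa^7).$$
Here $d_0=\tilde O(\kappa^4)$, $|d_1|\approx\kappa^5$, $|c_k|\approx\kappa^6$ and all $c_{k'}=\tilde O(\kappa^6)$. The signs of $d_1$ and $c_k$ are at our disposal.

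Both bases have $0<\mathcal E\le\kappa^8$, so $\varpi\cdot\Delta I=\tilde O(\kappa^8)$. By (12), this forces $d_0=-(\frac18+o(1))d_1$. Hence $\Delta y=(1+o(1))q_*d_1$, and the lemma follows. ∎

### Following the path

Let $J$ be the first vertex of the path, put $y=0$, and choose $z$ so that $\mathcal E=\kappa^8$ and $g_0'(z)>0$. The curve with this constant action and $\vartheta=s\varpi$ is admissible. For each successive edge, with label $k$, apply Lemma 6 in two stages.

1. Push $y$ towards $y^k$. After $\tilde O(\kappa^{-5})$ steps we have $y-y^k=\tilde O(\kappa^5)$. Meanwhile $J$ moves by $\tilde O(\kappa)$.
2. Keep pushing $y$ towards $y^k$, so that $\chi_{k'}(y)=\delta_{kk'}+\tilde O(\kappa^5)$. Now $\Delta J=c_kk+\tilde O(\kappa^7)$. Choose the sign of $c_k$ to advance along the edge. After $\tilde O(\kappa^{-6})$ steps the edge has been traversed, with error $\tilde O(\kappa)$.

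The definitions of admissible curves and good points do not change from step to step, so the constants in Lemma 6 are uniform. There are at most $q^C$ edges, so the total error in $J$ is $\tilde O(\kappa)$, which is less than $\kappa^{1/2}$. Also $|y|\le\varepsilon^2$ throughout. The sign of $g_0'(z)$ cannot change, because its modulus is at least $c\ell$ at every base and each step is $\tilde O(\kappa^4)$. Thus every base is good for the current label.

The nested pieces of the initial curve give a true orbit. Along it, $J$ moves by at least $\frac16$ in time at most $\kappa^{-7}=\exp(7q\log^2q)$. By (6), $q\asymp\varepsilon^{-1/\beta^r}$.

Finally, let $\varepsilon'$ be an arbitrary small number, and let $C_\sigma$ bound $\|f\|_\sigma$. Take the least $q$ with $C_\sigma\varepsilon\le\varepsilon'$, and replace $f$ by $\varepsilon f/\varepsilon'$. This proves Theorem B. ∎

The Corollary follows from $A_j\le2\alpha-1$ and the choice $\beta=\lfloor(\alpha-n^2)/2\rfloor$.

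## 6. Proof of Theorem C

Let $m$ be the least integer with $2^{m-1}\ge2n^2$. Then $2^m<8n^2$.

### Patterns

A *type* of order $l$ is a list $(V_i,\iota_i,\zeta_i)_{1\le i\le l}$. Here $V_1\subset\dots\subset V_l$ are linear subspaces, $\iota_i\in\{1,\dots,n\}$, and $\zeta_i\ne0$. Put $V_0=\{0\}$.

A *pattern* of this type for a function $g$ consists of $2^l$ distinct points, one of which is called the base point. Each point $p$ carries a subspace $W_p\subset V_l$, and we require $\nabla g(p)\perp W_p$. The points and subspaces are specified recursively.

- A pattern of order $0$ is a single point, with $W_p=\{0\}$.
- A pattern of order $l\ge1$ is the union of two disjoint patterns of the type truncated to order $l-1$. Their base points $p_0,p_1$ must have difference $d=p_1-p_0\in V_l$, with $\iota_l$-th coordinate $\zeta_l$. The new base point is $p_0$. We enlarge $W_{p_0}$ to $V_l$. We enlarge $W_{p_1}$ to $V_1$ if $l=1$, and to $V_{l-1}+\big(V_l\cap(V_{l-1}+\mathbb Rd)^\perp\big)$ if $l\ge2$.

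All points of a pattern lie in $p_0+V_l$.

Let $\mathcal G$ be the set of analytic $h$ that have a $C^D(B)$-neighbourhood in which no function has a pattern of order $m$ in $B$. This set is open by definition.

### Proof of statement 1

Fix a type and a base point, and let $j_l=\dim V_l$. Let $e_l$ be the least possible number of equations, $\sum_p\dim W_p$, minus the number of parameters needed to place the remaining points. Each union in the definition adds $j_l-1$ parameters. Hence $e_1=j_1+1$, and for $l\ge2$,
$$e_l\ge2e_{l-1}+2(j_l-j_{l-1})-1-(j_l-1).$$
So $e_l-j_l\ge2(e_{l-1}-j_{l-1})$, and $e_m\ge2^{m-1}\ge2n^2$. Letting the type and the base point vary adds at most $n(n-1)/2+m+n<2n^2$ parameters.

We use Kergin interpolation [K] with every node doubled. Given $2^m$ points of $B$ and $g\in C^D(B)$, it provides a polynomial of degree at most $2^{m+1}-1\le D$ with the same values and gradients as $g$ at these points. Its norm is at most $C\|g\|_{C^D}$, with $C$ independent of the points.

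In particular, the equations of a pattern impose independent affine conditions on a polynomial $P$ of degree at most $D$. By the count above, the definable set $\mathcal S$ of those $P$ for which $h+P$ has a pattern of order $m$ in $B$ has positive codimension. So does its closure.

If $h+P+g$ has such a pattern, then so does $h+P+g_*$, where $g_*$ is the Kergin interpolant of $g$ at the points of the pattern. Therefore $h+P\in\mathcal G$ whenever $P\notin\overline{\mathcal S}$. ∎

### Drift produces patterns

Extend $h|_B$ to a smooth compactly supported function, and take $C^D$ norms on $\mathbb R^n$. Put
$$L_m=K^{-40n^4},\qquad L_{l-1}=L_l^{100n^3},\qquad N_l=K^{2n^2(2^l-1)}.$$
Assume $\varepsilon\le L_0^3$. Note that $N_l\le L_m^{-2/5}$ for $l\le m$.

**Lemma 7.** For each $l\le m$ there is a list of at most $N_l$ types of order $l$ with the following property. Suppose that an arc has diameter at least $L_l$, and that $R_{L_l}\subset V^*$ along it, where $V^*$ is a $K$-subspace. Then some $g$ with $\|g-h\|_{C^D}\le L_l^{1/2}$ has a pattern of a listed type, with $V_l\subset V^*$, within distance $L_l$ of the arc.

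*Proof.* For $l=0$ take $g=h$. Let $l\ge1$, and write $L=L_l$.

*A subarc with small projected gradient.* Consider triples $(\Gamma,V,\lambda)$, where $\Gamma$ is a subarc of diameter $\lambda$ on which $R_\lambda\subset V$. Start with $V=V^*$ and $\lambda=L$.

If $d_V(p)>\lambda L$ at some $p\in\Gamma$, then $V'=R_{\lambda LK^{-n}}(p)$ is a proper subspace of $V$, by (2). By (3) we may pass to a triple $(\Gamma',V',\lambda L^2)$ with $p\in\Gamma'$. This can happen at most $n$ times. We end with
$$d_V\le\lambda L\ \text{ on }\Gamma,\qquad\lambda\in\{L,L^3,\dots,L^{2n+1}\}.$$
By Lemma 1, $\Gamma$ is within $L_{l-1}$ of a plane $\Pi$ with direction $V$.

*Two patterns of the same type.* The projection of $\Gamma$ to $\Pi$ is connected and has diameter at least $\lambda/2$. So, for some $\iota$, it contains $N_{l-1}+1$ points whose $\iota$-th coordinates form an arithmetic progression with step
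$$\lambda_*=\frac{\lambda}{2nN_{l-1}}\ge c\lambda L^{2/5}\ge L^{2n+2}.$$
Near each of these points take a subarc of $\Gamma$ of diameter $L_{l-1}$, and apply the induction hypothesis with $V^*=V$.

Two of the resulting patterns have the same type. Translate each of them, together with its function, by $O(L_{l-1})$, so that its base point becomes the corresponding chosen point of $\Pi$. Call these points $p_0$ and $p_1$, and put $d=p_1-p_0\in V$.

Glue the two functions to $h$ using cutoffs at scale $\lambda_*$. This gives a single function $g$ that has both patterns and satisfies
$$\|g-h\|_{C^D}\le CL_{l-1}^{1/2}\lambda_*^{-D}\le\lambda L.$$

*The new equations.* The vectors $\omega_i=\pi_V\nabla g(p_i)$, $i=0,1$, have size $O(\lambda L)$ and are orthogonal to $V_{l-1}$.

If $l=1$, subtract from $g$ a quadratic polynomial with gradient $\omega_i$ at $p_i$. Its Hessian can be taken of size $O(|\omega_1-\omega_0|/|d|)$.

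If $l\ge2$, let $\omega'$ be the component of $\omega_1-\omega_0$ orthogonal to $V_{l-1}+\mathbb Rd$, and subtract
$$\omega_0\cdot(p-p_0)+|d|^{-2}\big(\omega'\cdot(p-p_0)\big)\big(d\cdot(p-p_0)\big).$$
This polynomial is constant on each of the planes $p_i+V_{l-1}$, so the old equations are preserved. Its gradients at $p_0$ and $p_1$ are $\omega_0$ and $\omega_0+\omega'$, so the new equations hold with $V_l=V$.

In both cases, cut off the correction outside $2B$. Its norm is then at most $C\lambda L/\lambda_*\le CL^{3/5}$. So the corrected function is within $L^{1/2}$ of $h$.

The resulting type is determined by the previous type, $V$, $\iota$, $\lambda$ and the integer $\zeta_l/\lambda_*\in[1,N_{l-1}]$. The number of possibilities is at most $N_{l-1}^2(3K)^{n^2}n(n+1)\le N_l$. ∎

### Proof of statement 2

Let $a=1/\big(120n^4(100n^3)^m\big)$ and $K=\lfloor\varepsilon^{-a}\rfloor$. Then $\varepsilon\le L_0^3$.

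If $h\in\mathcal G$ and $\varepsilon$ is small, Lemma 7 with $l=m$ and $V^*=\mathbb R^n$ shows that every arc has diameter less than $L_m$. So $a$ is a stability exponent of $h$. Since $m<3+2\log_2n$, we have $a\ge(100n^3)^{-5-2\log_2n}$. ∎

## References

[A] V. I. Arnold, Instability of dynamical systems with many degrees of freedom, *Dokl. Akad. Nauk SSSR* 156 (1964).

[BL] D. Bambusi, B. Langella, A simple proof for a $C^\infty$ Nekhoroshev theorem, arXiv preprint (2020).

[Ba] S. Barbieri, Semi-algebraic geometry and generic Hamiltonian stability, *Adv. Math.* 482 (2025), 110643.

[BMM] S. Barbieri, J.-P. Marco, J. E. Massetti, Analytic smoothing and Nekhoroshev estimates for Hölder steep Hamiltonians, arXiv:2209.00612.

[Be] U. Bessi, An approach to Arnold's diffusion through the calculus of variations, *Nonlinear Anal.* 26 (1996); Arnold's example with three rotators, *Nonlinearity* 10 (1997).

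[BM] A. Bounemoura, J.-P. Marco, Improved exponential stability for near-integrable quasi-convex Hamiltonians, *Nonlinearity* 24 (2011).

[BN] A. Bounemoura, L. Niederman, Generic Nekhoroshev theory without small divisors, arXiv:0912.3725.

[CDG] A. Celletti, A. Dogkas, A. F. Guido, Effective stability estimates close to resonances with applications to rotational dynamics, arXiv:2604.04955.

[CLSV] B. V. Chirikov, M. A. Lieberman, D. L. Shepelyansky, F. M. Vivaldi, A theory of modulational diffusion, *Physica D* 14 (1985).

[DM] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

[GCB] M. Guzzo, L. Chierchia, G. Benettin, The steep Nekhoroshev's theorem, *Commun. Math. Phys.* 342 (2016), 569–601.

[GLF] M. Guzzo, E. Lega, C. Froeschlé, First numerical investigation of a conjecture by N. N. Nekhoroshev about stability in quasi-integrable systems, *Chaos* 21 (2011).

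[K] P. Kergin, A natural interpolation of $C^K$ functions, *J. Approx. Theory* 29 (1980); C. A. Micchelli, P. Milman, A formula for Kergin interpolation in $\mathbb R^k$, same volume.

[LN] P. Lochak, A. I. Neishtadt, Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian, *Chaos* 2 (1992).

[N] N. N. Nekhoroshev, An exponential estimate of the time of stability of nearly integrable Hamiltonian systems, *Russian Math. Surveys* 32 (1977).

[Ni1] L. Niederman, Hamiltonian stability and subanalytic geometry, *Ann. Inst. Fourier* 56 (2006).

[Ni2] L. Niederman, Prevalence of exponential stability among nearly integrable Hamiltonian systems, *Ergodic Theory Dynam. Systems* 27 (2007).

[P] J. Pöschel, Nekhoroshev estimates for quasi-convex Hamiltonian systems, *Math. Z.* 213 (1993).

[T] D. Treschev, Multidimensional symplectic separatrix maps, *J. Nonlinear Sci.* 12 (2002).

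[Y] Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, *Math. Ann.* 264 (1983).

[Z] K. Zhang, Speed of Arnold diffusion for analytic Hamiltonian systems, *Invent. Math.* 186 (2011).

[ZZ] J. Zhang, K. Zhang, Improved stability for analytic quasi-convex nearly integrable systems and optimal speed of Arnold diffusion, *Nonlinearity* 30 (2017), 2918–2929.
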